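\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\mm}{\mathfrak{m}}
\DeclareMathOperator{\Lip}{Lip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}

\title{No smooth invariant measures for the damped stochastic Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
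We show that the two-dimensional Euler equations with linear friction $\gamma>0$ and a smooth, non-degenerate additive noise have no invariant measure on smooth functions, whatever the size of $\gamma$. For every ergodic invariant measure, the maximal stretching rate $\lambda$ of the particle flow is positive and finite, and the H\"older exponent of the vorticity lies between $\gamma/\lambda$ and $\max\{1,\gamma/\lambda\}$. For $\gamma\ge\lambda$, which includes all large frictions, the exponent is therefore exactly $\gamma/\lambda$, the value suggested by the passive scalar picture of the enstrophy cascade. As a consequence, high norms of every smooth solution are almost surely unbounded in time.
\end{abstract}

\section{Introduction}

This paper is about the Euler equations on the two-dimensional torus with linear (Ekman) friction and additive noise:
\begin{align}\label{eq:Euler}
d\omega+(u\cdot\nabla\omega+\gamma\omega)\,dt=dW_t,\qquad u=K\omega:=\nabla^\perp\Delta^{-1}\omega ,
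\end{align}
where $\omega$ is the vorticity, $u$ is the velocity, $\gamma>0$, and $W$ is a spatially smooth Wiener process acting on every Fourier mode. Smooth data stay smooth for all time, and invariant measures exist. Our main result is that none of these measures charges the smooth functions, however strong the friction and however fast the Fourier coefficients of the noise decay. When the friction is at least the maximal stretching rate of the flow, we also find the exact H\"older exponent of the stationary vorticity.

\textbf{Two-dimensional turbulence with friction:} Equation \eqref{eq:Euler} is the standard inviscid model for the direct cascade in a fluid layer with bottom drag, see \cite{Kup}. Without friction, Kraichnan \cite{Kra} predicted the energy spectrum $k^{-3}$. With friction, Bernard \cite{Ber} and Nam, Ott, Antonsen, and Guzdar \cite{NOAG} predicted a steeper power law $k^{-3-\xi}$ with $0<\xi<\infty$, so that the stationary vorticity should have only finite regularity. The explanation, tested numerically in \cite{NOAG,BCMV}, is that the small scales of the vorticity behave like a passive scalar with lifetime $1/\gamma$. The H\"older exponent of such a scalar is the ratio of its decay rate to the stretching rate of the flow, see \cite{Chertkov,NLH}. For flows dominated by friction, an exponential spectrum has also been proposed \cite{Ver}.

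Two points of this picture need a proof. First, the Euler flow must actually stretch exponentially. Second, the contributions of the forcing at different times must not cancel. Cancellation can occur in exceptional cases even for a passive scalar, as in the dichotomy of Kaplan, Mallet-Paret, and Yorke \cite{KMY}. For a source independent of the velocity it is excluded by It\^o's isometry, but in \eqref{eq:Euler} the source generates the velocity.

\textbf{Invariant measures for the damped Euler equations:} Bessaih and Ferrario \cite{BF20} constructed invariant measures for \eqref{eq:Euler} with bounded vorticity. The absence of anomalous enstrophy dissipation is due to Constantin and Ramos \cite{CR} for deterministic forces and to Bessaih and Ferrario \cite{BF14} for random ones. If the friction is replaced by any positive power of $-\Delta$, the invariant measure is carried by smooth functions, as shown by Constantin, Glatt-Holtz, and Vicol \cite{CGV}. Recently, Bai, Feng, and Zhao \cite{BFZ} proved exponential mixing for bounded forcing and large friction, and Karlsen, Tang, and Wang \cite{KTW} obtained invariant measures for multiplicative noise. We know of no earlier upper bound on the almost sure regularity of the stationary vorticity, for any value of $\gamma$.

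\textbf{Lagrangian chaos and creation of small scales:} For the stochastic Navier-Stokes equations at fixed viscosity, Bedrossian, Blumenthal, and Punshon-Smith proved that the particle flow has a positive Lyapunov exponent \cite{BBP1} and derived Batchelor's law for a passive scalar \cite{BBP2}; see \cite{CZ} for an extension to degenerate noise. These proofs use parabolic smoothing, which \eqref{eq:Euler} lacks. For the deterministic Euler equations, fast growth of derivatives of the vorticity is known for special data, see for example \cite{KS,Zla}.

\textbf{Main result and idea of the proof:} Our results can be summarized as follows (see Theorems \ref{thm:main} and \ref{thm:chaos} and Corollary \ref{cor:main}).

\begin{enumerate}[i)]
\item \textit{For every $\gamma>0$ there is $\bar s<\infty$ such that no invariant measure of \eqref{eq:Euler} charges $C^{\bar s}$. The $C^{\bar s}$ norm of every solution is almost surely unbounded in time.}
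\item \textit{For every ergodic invariant measure, the Lipschitz constant of the particle flow grows at an exponential rate $\lambda\in(0,\infty)$, and the H\"older exponent $s_*$ of the vorticity satisfies $\gamma/\lambda\le s_*\le\max\{1,\gamma/\lambda\}$.}
\end{enumerate}

The lower bound on $s_*$ is an a priori estimate. The main points are the positivity of $\lambda$ and the upper bound, and for both we may assume $s_*>1$. This regularity allows us to compare the stationary solution $\omega$ with a solution $\tilde\omega$ driven by $dW+h\,dt$, where $h$ involves finitely many modes. Writing $\rho=\tilde\omega-\omega$ and $v=K\rho$, we choose $h=P_N(\epsilon F+v\cdot\nabla\omega)$, with $P_N$ a frequency cut-off, and get
\begin{align*}
\partial_t\rho+\tilde u\cdot\nabla\rho+\gamma\rho=\epsilon P_NF-(I-P_N)(v\cdot\nabla\omega).
\end{align*}
Up to a small error, $\rho$ is a damped passive scalar whose source $F$ is at our disposal. At the same time, $\tilde\omega$ is a typical stationary solution, by Girsanov's theorem. The change of measure is the one used for asymptotic couplings in \cite{HMS,GMR}, but our control cancels the feedback term instead of damping the low modes. We have no moment bound on $\nabla\omega$, so we control $\rho$ with a Lyapunov function carrying a random weight, whose logarithmic derivative is bounded in terms of $\|\nabla u\|_\infty$.

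If there were no stretching, the flows of $\omega$ and $\tilde\omega$ would differ asymptotically by a diffeomorphism which we can nearly prescribe. This contradicts Ledrappier's invariance principle \cite{Led}, in the same way as the holonomy arguments of \cite{AV}. Once there is stretching, two particles approach each other at any rate below $\lambda$ while carrying different values of $e^{\gamma t}\rho$. This is incompatible with $\omega$ and $\tilde\omega$ both having more than $\gamma/\lambda$ derivatives.

\textbf{Organization of the paper:} Section 2 contains the setting and the statements. Section 3 gives the a priori bounds, and Section 4 constructs the coupling. We prove exponential stretching in Section 5 and the upper bound on the regularity in Section 6. Three technical lemmas are proved in the Appendix.

\section{Assumptions and Main Results}

Let $\T^2=\R^2/(2\pi\Z)^2$, with normalized Lebesgue measure $dx$, distance $|x-y|$, and diameter $d_0$. All vorticities have zero mean. We write $\|\cdot\|_p$ for the $L^p$ norm, and matrices carry the operator norm. The space $C^s$ is the usual one for integer $s$ and the H\"older space otherwise. Let $(e_k)_{k\in\Z^2\setminus\{0\}}$ be the orthonormal basis of sines and cosines.

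\begin{assumption}\label{ass:noise}
We have $\gamma>0$ and $W=\sum_k q_ke_kW^k$, where the $W^k$ are independent Brownian motions, $q_k\neq0$ for every $k$, and $\sum_k|k|^n|q_k|<\infty$ for every $n$.
\end{assumption}

This assumption is in force throughout. We use the following facts from \cite{BF20}. For each datum in $L^\infty$, equation \eqref{eq:Euler} has a unique solution with vorticity bounded on finite time intervals, and this solution is constructed pathwise. It is sequentially continuous in the datum for the weak-$*$ topology. The solutions define a Markov semigroup on $L^\infty$, with the weak-$*$ Borel $\sigma$-algebra, which has an invariant probability measure. We also use the classical Calder\'on-Zygmund and Schauder estimates for $K$, and the persistence of $C^s$ regularity for $s\notin\N$ (see \cite{MB}).

Every invariant measure is a mixture of ergodic ones. Given an ergodic invariant measure $\mu$, let $\Prob$ be the law on $\Omega=C(\R;H^{-1})$ of the corresponding stationary solution $(\omega_t)_{t\in\R}$. The shift flow $(\vartheta_t)$ is ergodic. The increments of $W$ are read off from \eqref{eq:Euler}, and those after time $t$ are independent of $\F_t=\sigma(\omega_r:r\le t)$.

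Since $u$ is log-Lipschitz, it has an area-preserving flow. We denote by $\Phi_{r,t}$ the map sending the position of a particle at time $r$ to its position at time $t$, and we set $\Phi_t=\Phi_{0,t}$. The two quantities of interest are
\begin{align*}
\lambda=\lim_{t\to\infty}\frac1t\log\Lip(\Phi_t),\qquad s_*=\sup\{s>0:\omega_0\in C^s\}.
\end{align*}
By ergodicity and persistence of regularity, $s_*$ is almost surely constant.

\begin{theorem}\label{thm:main}
For every ergodic invariant measure of \eqref{eq:Euler}, the limit $\lambda$ exists almost surely, is deterministic, and satisfies $0<\lambda<\infty$. Moreover,
\begin{align*}
\frac\gamma\lambda\le s_*\le\max\Big\{1,\frac\gamma\lambda\Big\}.
\end{align*}
For $\gamma\ge1$ we have $\lambda\le C\gamma^{-1/2}$, with $C$ depending only on $(q_k)$. In particular, $s_*=\gamma/\lambda$ for all sufficiently large $\gamma$.
\end{theorem}

\begin{theorem}\label{thm:chaos}
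If $\gamma>2\lambda$, then $\lim_{t\to\infty}t^{-1}\log|D\Phi_t(x)|>0$ for $\Prob\otimes dx$-almost every $(\omega,x)$.
\end{theorem}

\begin{corollary}\label{cor:main}
There is $\bar s<\infty$, depending only on $\gamma$ and $(q_k)$, with the following properties.
\begin{itemize}
\item[a)] Every invariant measure of \eqref{eq:Euler} gives zero mass to $C^{\bar s}$.
\item[b)] For every deterministic datum in $L^\infty$ and every $R>0$, the solution satisfies
\begin{align*}
\lim_{T\to\infty}\frac1T\int_0^T\Prob(\|\omega_t\|_{C^{\bar s}}\le R)\,dt=0.
\end{align*}
In particular, $\sup_{t\ge0}\|\omega_t\|_{C^{\bar s}}=\infty$ almost surely.
\item[c)] Let $\mu_\nu$ be an invariant measure of \eqref{eq:Euler} with the viscous term $\nu\Delta\omega\,dt$ added on the right. Then $\mu_\nu(\|\omega\|_{C^{\bar s}}\le R)\to0$ as $\nu\to0$, for every $R>0$.
\end{itemize}
\end{corollary}

\begin{remark}
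Let $\mathcal E_j$ be the kinetic energy of the stationary solution at time $0$ in the shell $2^j\le|k|<2^{j+1}$. By Theorem \ref{thm:main} and the Sobolev embeddings, almost surely
\begin{align*}
\limsup_{j\to\infty}j^{-1}\log_2\mathcal E_j=-2-\xi,\qquad 0<2s_*\le\xi\le2s_*+2<\infty .
\end{align*}
In this sense the spectrum is a power law $k^{-3-\xi}$ for every friction, and it never decays exponentially.
\end{remark}

\begin{remark}
We do not determine $\xi$, nor the exact value of $s_*\in[\gamma/\lambda,1]$ when $\gamma<\lambda$. Our statements concern typical realizations and not averaged structure functions. We need all modes to be forced because the cut-off $N$ in Section 4 depends on $\mu$. Uniqueness of the invariant measure is not assumed.
\end{remark}

From now on we fix an ergodic invariant measure. The letter $C$ denotes deterministic constants, and $\CC$ denotes almost surely finite functions of the stationary path. Both may change from line to line.

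\section{Lower Bound on the Regularity}

For $\kappa>0$, let $Z_t=\int_{-\infty}^te^{-\kappa(t-r)}dW_r$ and $\eta=\omega-Z$. Then
\begin{align}\label{eq:eta}
\partial_t\eta+u\cdot\nabla\eta+\gamma\eta=G:=(\kappa-\gamma)Z-u\cdot\nabla Z .
\end{align}
We introduce the stationary processes
\begin{align*}
B_t=\|G_t\|_{C^{1/2}}+\|Z_t\|_{C^1},\qquad A_t=\int_\R e^{-\gamma|t-r|}B_r\,dr,\qquad L_t=\|\nabla u_t\|_\infty .
\end{align*}
Since $W^{1,4}\hookrightarrow C^{1/2}$, we have, with an absolute constant,
\begin{align}\label{eq:B}
B_t\le C(1+\kappa+\gamma+\|\omega_t\|_4)\|Z_t\|_{C^2}.
\end{align}
The following moment bound is proved in the Appendix.

\begin{lemma}\label{lem:moments}
For every $p>0$ there is $\kappa$ such that $\E e^{pA_0}\le C$. Here $\kappa$ and $C$ depend only on $p$, $\gamma$, and $(q_k)$. If $W$ is replaced by $\sigma W$ with $\sigma\in(0,1]$, then $\E e^{pA_0/\sigma}\le C$ with the same $\kappa$ and $C$.
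\end{lemma}

We integrate \eqref{eq:eta} along characteristics from time $-n$. By stationarity, $e^{-\gamma n}\|\eta_{-n}\|_\infty\to0$ in probability, and therefore
\begin{align}\label{eq:rep}
\eta_t=\int_{-\infty}^te^{-\gamma(t-r)}\,G_r\circ\Phi_{t,r}\,dr .
\end{align}
In particular, $\eta$ is continuous and $\|\eta_t\|_\infty\le A_t$. We first show that the velocity is Lipschitz. The reason is that vorticity takes time to reach small scales, and it is damped on the way.

\begin{proposition}\label{prop:Lip}
We have $\E L_0<\infty$. For $\gamma\ge1$, $\E L_0\le C\gamma^{-1/2}$ with $C$ depending only on $(q_k)$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:Lip}]
For $j\ge0$, let
\begin{align*}
m_t(j)=\sup\{|\eta_t(x)-\eta_t(y)|:|x-y|\le d_0e^{-j}\}.
\end{align*}
This function is non-increasing in $j$ and at most $2A_t$. The kernel $\mathsf k$ of $K$ satisfies $|\mathsf k(z)|\le C|z|^{-1}$ and $|\nabla \mathsf k(z)|\le C|z|^{-2}$. We write
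\begin{align*}
K\eta_t(x)-K\eta_t(y)=\int(\mathsf k(x-z)-\mathsf k(y-z))(\eta_t(z)-\eta_t(x))\,dz
\end{align*}
and split the integral at $|z-x|=2|x-y|$. Adding the contribution of $Z$, we obtain an absolute constant $C_0$ such that
\begin{align}\label{eq:BS}
\frac{|u_t(x)-u_t(y)|}{|x-y|}\le C_0\Big(A_t+B_t+\int_0^jm_t\Big)\qquad\text{if }|x-y|=d_0e^{-j}.
\end{align}
Let $\Lambda_t(j)$ be the right side of \eqref{eq:BS} plus $4\gamma$; it is Lipschitz in $j$. For $t\ge r$, define $J_r(t)$ by
\begin{align*}
\dot J_r=\Lambda_t(J_r),\qquad J_r(r)=0,
\end{align*}
so that $J_r(t)\ge4\gamma(t-r)$.

Consider two particles at distance $d_0e^{-j(\tau)}$ at time $\tau$. By \eqref{eq:BS}, $j'\le\Lambda_\tau(j)$. By comparison, if $j(t)\ge J_r(t)$, then $j(\tau)\ge J_r(\tau)\ge4\gamma(\tau-r)$ for all $\tau\in[r,t]$. Inserting this in \eqref{eq:rep} gives
\begin{align}\label{eq:age}
m_t(J_r(t))\le d_0^{1/2}\int_{-\infty}^te^{-\gamma(t-\tau)}e^{-2\gamma(\tau-r)_+}B_\tau\,d\tau\le d_0^{1/2}A_r\,e^{-\gamma(t-r)} .
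\end{align}
Since $m_t$ is non-increasing, we have for $t\ge r$
\begin{align*}
\frac d{dt}(J_{r-1}-J_r)\le C_0\,m_t(J_r)\,(J_{r-1}-J_r).
\end{align*}
At $t=r$, the difference equals $J_{r-1}(r)$. This is at most $e^{C(1+A_r)}$, because $\Lambda_\tau(j)\le C(1+A_\tau+B_\tau)(1+j)$ and $\int_{r-1}^r(A_\tau+B_\tau)\,d\tau\le2e^\gamma A_r$. Gr\"onwall's lemma and \eqref{eq:age} now yield
\begin{align*}
0\le J_{r-1}(t)-J_r(t)\le e^{C_1(1+A_r)},\qquad t\ge r,
\end{align*}
where $C_1$ depends only on $\gamma$. The intervals $[J_{-n}(0),J_{-n-1}(0)]$, $n\ge0$, cover $[0,\infty)$. Hence, by \eqref{eq:age} again,
\begin{align*}
\int_0^\infty m_0\le d_0^{1/2}\sum_{n\ge0}e^{-\gamma n}A_{-n}\,e^{C_1(1+A_{-n})}.
\end{align*}
With \eqref{eq:BS} and $\E B_0=\gamma\,\E A_0/2$, this gives $\E L_0\le C\,\E[A_0e^{C_1A_0}]$. We fix $\kappa$ by Lemma \ref{lem:moments} with $p=C_1+1$, and the first claim follows.

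For the second claim, note that $\gamma^{-1}\omega_{t/\gamma}$ solves \eqref{eq:Euler} with friction $1$ and a noise distributed as $\sigma W$, where $\sigma=\gamma^{-3/2}$. The last part of Lemma \ref{lem:moments} then gives $\gamma^{-1}\E L_0\le C\sigma$.
\end{proof}

Let $a(r,t)=\log\Lip(\Phi_{r,t})$. A matrix in $SL_2(\R)$ has the same norm as its inverse, so $0\le a(r,t)=a(t,r)\le|\int_r^tL_\tau\,d\tau|$. By Kingman's theorem, $\lambda$ exists and
\begin{align*}
\lambda=\inf_{T>0}T^{-1}\E\,a(0,T)\le\E L_0 .
\end{align*}
For $r<t$, we cut $[r,t]$ along a grid of step $T$ and average over the position of the grid:
\begin{align*}
a(r,t)\le\frac1T\int_r^ta(\tau,\tau+T)\,d\tau+\int_r^{r+T}L_\tau\,d\tau+\int_{t-T}^tL_\tau\,d\tau .
\end{align*}
Taking $T$ large and applying Birkhoff's theorem in both time directions, we find, for every $\delta>0$,
\begin{align}\label{eq:two}
a(r,t)\le\lambda|t-r|+\delta(|r|+|t|)+\CC,\qquad r,t\in\R.
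\end{align}

We call a non-negative process $X$ \emph{tempered} if $\sup_te^{-\delta|t|}X_t<\infty$ almost surely for every $\delta>0$. By the Borel-Cantelli lemma, a stationary process with $\E\sup_{[0,1]}X<\infty$ is tempered. This applies to $A_t$, to all the norms $\|Z_t\|_{C^n}$, and to $\|\omega_t\|_\infty$. The next two lemmas are proved in the Appendix.

\begin{lemma}\label{lem:comp}
Let $s>0$. If $s\ge1$, assume that $\|u_t\|_{C^s}$ is tempered. Then, for every $\delta>0$,
\begin{align*}
\|f\circ\Phi_{t,r}\|_{C^s}\le\CC\,e^{s\lambda|t-r|+\delta(|r|+|t|)}\|f\|_{C^s}\qquad\text{for all }r,t\in\R,\ f\in C^s .
\end{align*}
\end{lemma}

\begin{lemma}\label{lem:temp}
If $\beta\in(0,1)$ and $s_*>1+\beta$, then $\|\omega_t\|_{C^{1+\beta}}$ is tempered.
\end{lemma}

\begin{proposition}\label{prop:lower}
We have $s_*\ge\gamma/\lambda$, with the convention $\gamma/0=\infty$.
\end{proposition}

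\begin{proof}[Proof of Proposition~\ref{prop:lower}]
We show by induction on $\lfloor s\rfloor$ that $\|\omega_t\|_{C^s}$ is tempered for every non-integer $s>0$ with $s\lambda<\gamma$. If $s<1$, then $\|u\|_{C^s}\le C\|\omega\|_\infty$. If $s>1$, then $\|u\|_{C^s}\le C\|\omega\|_{C^{s-1}}$. In both cases $\|u_t\|_{C^s}$ is tempered, and so is $\|G_t\|_{C^s}$. By \eqref{eq:rep} and Lemma \ref{lem:comp}, for $0<\delta<\gamma-s\lambda$,
\begin{align*}
\|\eta_t\|_{C^s}\le\CC\int_{-\infty}^te^{-(\gamma-s\lambda)(t-r)+\delta(|r|+|t|)}\,dr\le\CC e^{2\delta|t|}.
\end{align*}
This completes the induction.
\end{proof}

\section{A Coupling with a Passive Difference}

In this section we assume $s_*>1$, and we fix $\beta\in(0,1/2)$ with $1+\beta<s_*$. By Lemma \ref{lem:temp}, the process
\begin{align*}
Y_t=\sup_{r\in\R}e^{-|t-r|}\big(1+\|\omega_r\|_{C^{1+\beta}}\big)
\end{align*}
is finite, stationary, and tempered, and $\log Y$ is $1$-Lipschitz. It is not adapted, and we use it only in pathwise estimates. The norm $\|u_t\|_{C^2}$ is also tempered. Hence Lemma \ref{lem:comp}, applied to the sines and cosines of the coordinates, gives for every $\delta>0$
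\begin{align}\label{eq:D2}
\|D\Phi_{r,t}\|_\infty^2+\|D^2\Phi_{r,t}\|_\infty\le\CC\,e^{2\lambda|t-r|+\delta(|r|+|t|)} .
\end{align}

Let $P_N$ be the convolution with the product Fej\'er kernel of order $N$, and let $Q_N=I-P_N$. This kernel is a trigonometric polynomial and a probability density, and its moment of order $\beta$ is $O(N^{-\beta})$. Thus $P_N$ is a contraction on every $L^p$, and
\begin{align}\label{eq:Fejer}
\|Q_Nf\|_2\le CN^{-\beta}\sup_{z\neq0}\frac{\|f(\cdot+z)-f\|_2}{|z|^{\beta}},\qquad\|Q_Nf\|_{C^{\beta/2}}\le CN^{-\beta/2}\|f\|_{C^\beta}.
\end{align}

By a \emph{source} we mean a progressively measurable process $(F_t)_{t\ge0}$ of mean-zero functions which vanishes for $t>1$ and satisfies $\sup_t\|F_t\|_{C^1}<\infty$ almost surely. Given a source and $\epsilon\in[0,1]$, we consider for $t\ge0$ the equation
\begin{align}\label{eq:control}
d\tilde\omega+(\tilde u\cdot\nabla\tilde\omega+\gamma\tilde\omega)\,dt=dW_t+h\,dt,\qquad h=P_N(\epsilon F+v\cdot\nabla\omega),
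\end{align}
where $\tilde u=K\tilde\omega$ and $v=\tilde u-u$. The initial datum is either $\omega_0$ or a deterministic $y\in C^{1+\beta}$. In the first case we set $\tilde\omega_t=\omega_t$ for $t\le0$, so that $\tilde\omega$ is a random element of $\Omega$.

The control $h$ is a continuous affine function of $\tilde u\in L^2$ with values in a finite-dimensional space of smooth functions, and \eqref{eq:v} below bounds it on finite intervals. So the classical pathwise theory gives a unique global adapted solution in $C^{1+\beta}$. We denote its flow by $\tilde\Phi$. The difference $\rho=\tilde\omega-\omega$ solves
\begin{align}\label{eq:rho}
\partial_t\rho+\tilde u\cdot\nabla\rho+\gamma\rho=\epsilon P_NF+\RR,\qquad\RR=-Q_N(v\cdot\nabla\omega).
\end{align}
The following lemma is the key estimate.

\begin{lemma}\label{lem:coupling}
For every $\delta\in(0,\gamma)$ there is a deterministic $N_0$ such that, for $N\ge N_0$ and $t\ge0$,
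\begin{align}\label{eq:L2}
\|\rho_t\|_2\le\CC(\epsilon+\|\rho_0\|_2)\,e^{-(\gamma-\delta/2)t}.
\end{align}
If $\tilde\omega_0=\omega_0$, then also
\begin{align}\label{eq:sup}
\|\rho_t\|_\infty+N^{\beta/2}\|\RR_t\|_{C^{\beta/2}}\le\CC\epsilon\,e^{-(\gamma-\delta)t}.
\end{align}
The constant $\CC$ depends on $\delta$ and $F$, but not on $N$ or $\epsilon$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:coupling}]
By \eqref{eq:Fejer} and the bounds $\|v\|_{H^1}\le C\|\rho\|_2$ and $\|v\|_{C^{1/2}}\le C\|\rho\|_4$, we have
\begin{align}\label{eq:R}
\|\RR\|_p\le2Y\|v\|_p,\quad\|\RR\|_2\le CN^{-\beta}Y\|\rho\|_2,\quad\|\RR\|_{C^{\beta/2}}\le CN^{-\beta/2}Y\|\rho\|_4 .
\end{align}
The difference of the velocities solves $\partial_tv+\tilde u\cdot\nabla v+v\cdot\nabla u+\gamma v=Kh$ up to a gradient. Moreover, $\|K\operatorname{div}(\omega v)\|_2\le\|\omega\|_\infty\|v\|_2\le2L\|v\|_2$. Therefore
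\begin{align}\label{eq:v}
\frac d{dt}\|v\|_2\le(3L-\gamma)\|v\|_2+\epsilon\|F\|_2 .
\end{align}
For a constant $R$ to be chosen, we define the Lyapunov function
\begin{align*}
\Xi=\|\rho\|_2+w\|v\|_2,\qquad w=Y^2/R .
\end{align*}
We have $\dot w\le2w$. Since $\|v\|_2\le\|\rho\|_2$, we also have $w\|v\|_2\le\min\{w,1\}\,\Xi$. The first two bounds in \eqref{eq:R} give
\begin{align*}
\|\RR\|_2\le\min\{2R/Y,\ CN^{-\beta}Y\}\,\Xi\le C(RN^{-\beta})^{1/2}\,\Xi,
\end{align*}
where $Y$ no longer appears. Combining this with \eqref{eq:rho} and \eqref{eq:v}, we arrive at
\begin{align*}
\dot\Xi\le\Big[-\gamma+(2+3L)\min\{w,1\}+C(RN^{-\beta})^{1/2}\Big]\Xi+\epsilon(1+w)\|F\|_2 .
\end{align*}
By Proposition \ref{prop:Lip} and dominated convergence, we can fix $R$ so that $\E[(2+3L_0)\min\{w_0,1\}]<\delta/4$. We then fix $N_0$ so that $C(RN_0^{-\beta})^{1/2}\le\delta/4$. Birkhoff's theorem and Gr\"onwall's lemma give \eqref{eq:L2}.

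Now let $\rho_0=0$. Since $\tilde\Phi$ preserves area, \eqref{eq:rho} implies
\begin{align}\label{eq:Duh}
\|\rho_t\|_p\le\int_0^te^{-\gamma(t-r)}\big(\epsilon\|F_r\|_p+\|\RR_r\|_p\big)\,dr .
\end{align}
For $p=4$ we use $\|\RR\|_4\le CY\|\rho\|_2$, the bound \eqref{eq:L2}, and the temperedness of $Y$. This gives $\|\rho_t\|_4\le\CC\epsilon e^{-(\gamma-3\delta/4)t}$. The last bound in \eqref{eq:R} then gives the estimate of $\RR$ in \eqref{eq:sup}, and \eqref{eq:Duh} with $p=\infty$ gives the estimate of $\rho$.
\end{proof}

\begin{lemma}\label{lem:Girsanov}
Let $N\ge N_0$. If $\tilde\omega_0=y$, the law of $\tilde\omega$ is absolutely continuous with respect to the law of the solution of \eqref{eq:Euler} starting from $y$. If $\tilde\omega_0=\omega_0$, the law of $\tilde\omega$ on $\Omega$ is absolutely continuous with respect to $\Prob$, and it converges to $\Prob$ in total variation as $\epsilon\to0$ with $N$ and $F$ fixed.
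\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:Girsanov}]
The control involves finitely many modes, and no $q_k$ vanishes. By \eqref{eq:L2}, its cost satisfies
\begin{align*}
S:=\int_0^\infty\sum_kq_k^{-2}\langle h_t,e_k\rangle^2dt\le C_N\int_0^\infty\big(\epsilon\|F_t\|_2+Y_t\|\rho_t\|_2\big)^2dt\le C_N\,\CC(\epsilon+\|\rho_0\|_2)^2 .
\end{align*}
Let $h^M$ be the control switched off when its accumulated cost reaches $M$. By Girsanov's theorem, there is an equivalent probability, equal to $\Prob$ on $\F_0$, under which $(W_t-W_0+\int_0^th^M_r\,dr)_{t\ge0}$ is a copy of the noise independent of $\F_0$. Its density has variance at most $e^M-1$. On the event $\{S<M\}$, $\tilde\omega$ is the pathwise solution of \eqref{eq:Euler} driven by this process. Letting $M\to\infty$ proves absolute continuity. In the case $\tilde\omega_0=\omega_0$, the total variation distance is at most $\Prob(S\ge M)+(e^M-1)^{1/2}$. We let $\epsilon\to0$ and then $M\to0$.
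\end{proof}

The next consequence is needed only to make $\bar s$ independent of the invariant measure.

\begin{lemma}\label{lem:unique}
At most one ergodic invariant measure has $s_*>1$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:unique}]
Let $\mu$ and $\mu'$ be two such measures, and take $\beta$ suitable for both. Fix a bounded Lipschitz function $\phi$ on $L^2$. By Birkhoff's theorem, there is $y\in C^{1+\beta}$ such that the time averages of $\phi$ along the solution starting from $y$ converge almost surely to $\int\phi\,d\mu'$. By Lemma \ref{lem:Girsanov}, the same holds for the solution $\tilde\omega$ of \eqref{eq:control} with $\tilde\omega_0=y$ and $\epsilon=0$. By \eqref{eq:L2}, these averages also converge to $\int\phi\,d\mu$. Hence $\mu=\mu'$.
\end{proof}

\section{Exponential Stretching}

We use the invariance principle in the following form (\cite[Theorem 1]{Led}, see also \cite[Theorem A]{AV}). We write $\mathrm P^1$ for the real projective line.

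\begin{theorem}[Ledrappier]\label{thm:Led}
Let $T$ be an invertible measure-preserving map of a Lebesgue probability space $(X,\mathcal A,P)$, and let $M:X\to SL_2(\R)$ satisfy $\log|M|\in L^1$. Let $\mathcal B$ be a sub-$\sigma$-algebra such that $T^{-1}\mathcal B\subset\mathcal B$, the $T^n\mathcal B$ generate $\mathcal A$, and $M$ is $\mathcal B$-measurable. Assume that the Lyapunov exponents of $M$ vanish almost everywhere. Consider a probability on $X\times\mathrm P^1$ which projects to $P$ and is invariant under $(z,\theta)\mapsto(Tz,M(z)\theta)$. Then its conditional measures on $\mathrm P^1$ are $\mathcal B$-measurable up to null sets.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:chaos}]
We allow $\lambda=0$ in this proof. Since $\gamma>2\lambda$, Proposition \ref{prop:lower} gives $s_*>2$, and Section 4 applies.

The map $f(\omega,x)=(\vartheta_1\omega,\Phi_1(x))$ preserves $\Prob\otimes dx$. By Oseledets' theorem, the limit $\chi(\omega,x)=\lim_nn^{-1}\log|D\Phi_n(x)|\ge0$ exists almost everywhere, and it agrees with the corresponding limit for $\Phi_{-n}$. By \eqref{eq:two}, it is also the limit in continuous time. Hence the set $\mathcal N=\{\chi=0\}$ is invariant, and it belongs to $\mathcal B=\F_0\otimes\mathcal B(\T^2)$ up to a null set. Suppose by contradiction that $\mathcal N$ has positive measure.

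\emph{Step 1: a measure built from the future and determined by the past.} Let $\ell$ be the uniform probability on $\mathcal M=\T^2\times\mathrm P^1$. For a diffeomorphism $\Psi$ of $\T^2$, let $\hat\Psi(x,\theta)=(\Psi(x),D\Psi(x)\theta)$. Define the random probabilities
\begin{align*}
\mm_n=\frac1n\sum_{j=0}^{n-1}(\hat\Phi_j^{-1})_*\ell .
\end{align*}
Let $(\phi_i)$ be dense in the unit ball of $C(\mathcal M)$. The sequence $(2^{-i}\int\phi_i\,d\mm_n)_i$ is bounded in $L^2(\Omega;\ell^2(\N))$. By Mazur's lemma and passage to a subsequence, there are finite convex combinations of $\mm_n,\mm_{n+1},\dots$, with deterministic coefficients, which almost surely converge weakly to a random probability $\mm$. Its projection on $\T^2$ is $dx$.

The measures $(\hat\Phi_1)_*\mm_n(\omega)$ and $\mm_n(\vartheta_1\omega)$ differ by at most $2/n$ in total variation. Thus $(\hat\Phi_1)_*\mm(\omega)=\mm(\vartheta_1\omega)$. We apply Theorem \ref{thm:Led} on $\mathcal N$, with $T=f^{-1}$ and $M=D\Phi_{-1}$. It shows that the random measure
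\begin{align*}
\mm'(\omega)=\mathbf 1_{\{\chi(\omega,\cdot)=0\}}\,\mm(\omega)
\end{align*}
agrees almost surely with a function of $(\omega_t)_{t\le0}$. By our assumption, it is nonzero with positive probability.

\emph{Step 2: a pulse.} Let $U$ be one of the shears $(\sin x_2,0)$ and $(0,\sin x_1)$, and let $g$ be its vorticity. For $t_0\in(0,1)$, take a non-negative $b\in C_c^\infty(0,t_0)$ with $\int b=1$. We solve \eqref{eq:control} with $\tilde\omega_0=\omega_0$ and
\begin{align*}
F=(b'+\gamma b)g+b\,u\cdot\nabla g .
\end{align*}
Fix $\delta>0$ with $2\lambda+4\delta<\gamma$, and let $N\ge N_0$. The function $\rho'=\rho-\epsilon bg$ vanishes at time $0$ and solves
\begin{align*}
\partial_t\rho'+\tilde u\cdot\nabla\rho'+\gamma\rho'=\RR-\epsilon Q_NF-\epsilon b\,v\cdot\nabla g .
\end{align*}
By \eqref{eq:Fejer} and \eqref{eq:sup}, the $C^{\beta/2}$ norm of the right side is at most $\CC\epsilon(N^{-\beta/2}+\epsilon)e^{-(\gamma-\delta)t}$.

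Let $H(\omega)=\sup_{t\ge0}\int_0^t(L_r-\E L_0-1)\,dr$. This is almost surely finite, and so is $H(\tilde\omega)$, by Lemma \ref{lem:Girsanov}. Choose $\alpha\in(0,\beta/2]$ with $\alpha(\E L_0+1)\le\delta$. Then $\Lip(\tilde\Phi_{t,r})^\alpha\le e^{H(\tilde\omega)+\delta t}$ for $0\le r\le t$. Integrating along $\tilde\Phi$, we get
\begin{align}\label{eq:rhoprime}
\|K\rho'_t\|_{C^1}\le C\|\rho'_t\|_{C^\alpha}\le\CC e^{H(\tilde\omega)}\epsilon(N^{-\beta/2}+\epsilon)\,e^{-(\gamma-2\delta)t}.
\end{align}

The maps $\Psi_t=\Phi_t^{-1}\circ\tilde\Phi_t$ form the flow of the vector field $\Phi_t^*v_t:=(D\Phi_t)^{-1}\,v_t\circ\Phi_t$. Since $\det D\Phi_t=1$, the bound \eqref{eq:D2} shows that $\Phi_t^*$ has norm at most $\CC e^{(2\lambda+\delta)t}$ on $C^1$ vector fields. As $v=\epsilon bU+K\rho'$, we deduce from \eqref{eq:rhoprime} that
\begin{align}\label{eq:I}
\mathcal I:=\frac1\epsilon\int_0^\infty\|\Phi_t^*v_t-\epsilon bU\|_{C^1}\,dt\le\sup_{t\in[0,t_0]}\|\Phi_t^*U-U\|_{C^1}+\CC e^{H(\tilde\omega)}(N^{-\beta/2}+\epsilon).
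\end{align}
In particular, $\Psi_t$ converges in $C^1$, together with its inverse, to an area-preserving diffeomorphism $\Psi$.

\emph{Step 3: $\hat\Psi$ preserves $\mm'$.} By absolute continuity, the limits defining $\mm$ and $\chi$ also exist for the path $\tilde\omega$. We have $\tilde\Phi_j=\Phi_j\circ\Psi_j$, and $\hat\Psi_j^{-1}\to\hat\Psi^{-1}$ uniformly. Therefore $\mm(\tilde\omega)=(\hat\Psi^{-1})_*\mm(\omega)$. Similarly,
\begin{align*}
n^{-1}\log|D\tilde\Phi_n|=n^{-1}\log|D\Phi_n|\circ\Psi_n+O(1/n).
\end{align*}
The right side converges in measure to $\chi(\omega,\Psi(\cdot))$, because the $\Psi_n$ preserve area and converge uniformly. It follows that $\mm'(\tilde\omega)=(\hat\Psi^{-1})_*\mm'(\omega)$.

On the other hand, $\tilde\omega$ and $\omega$ have the same past. Step 1 and absolute continuity give $\mm'(\tilde\omega)=\mm'(\omega)$. So $\hat\Psi$ almost surely preserves $\mm'(\omega)$.

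\emph{Step 4: conclusion.} The first term on the right of \eqref{eq:I} tends to $0$ with $t_0$. The constant $\CC$ there does not depend on $N$ or $\epsilon$. For fixed $N$, the law of $H(\tilde\omega)$ converges in total variation to that of $H(\omega)$ as $\epsilon\to0$. Given $i\in\N$, we can therefore choose first $t_0$, then $N$, and then $\epsilon=1/n$ with $n$ an integer, so that $\Prob(\mathcal I>2^{-i})\le2^{-i}$.

Concatenating $n$ copies of the field $\Phi_t^*v_t$, we see that $\Psi^n$ is the endpoint of the flow of a field $\bar b(t)U+V_t$, where $\bar b\ge0$, $\int\bar b=1$, and $\int\|V_t\|_{C^1}dt=\mathcal I$. If $\mathcal I\le1$, Gr\"onwall's lemma shows that $\Psi^n$ is within $C\mathcal I$ of the time-one map of $U$ in $C^1$. By Step 3 and the Borel-Cantelli lemma, $\mm'$ is almost surely invariant under the lifts of both maps
\begin{align*}
(x_1,x_2)\mapsto(x_1+\sin x_2,x_2),\qquad(x_1,x_2)\mapsto(x_1,x_2+\sin x_1).
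\end{align*}
Under iteration of the first map, every direction at a point with $\cos x_2\ne0$ converges to the horizontal one. The projection of $\mm'$ on $\T^2$ is absolutely continuous, so Poincar\'e's recurrence theorem shows that $\mm'$ is carried by horizontal directions. The second map shows that it is carried by vertical directions. Hence $\mm'=0$ almost surely, a contradiction.
\end{proof}

\begin{corollary}\label{cor:pos}
For every $\gamma>0$ we have $\lambda>0$.
\end{corollary}

\begin{proof}[Proof of Corollary~\ref{cor:pos}]
If $\lambda=0$, then $\gamma>2\lambda$, and the proof above gives $0<\chi\le\lambda$ almost everywhere, which is absurd.
\end{proof}

\section{Upper Bound on the Regularity}

We first find two particles which approach each other at nearly the maximal rate.

\begin{lemma}\label{lem:pair}
Assume $s_*>1$ and let $\lambda'\in(0,\lambda)$. Almost surely, there are points $x\ne y$ such that $\sup_{t\ge0}e^{\lambda't}|\Phi_t(x)-\Phi_t(y)|<\infty$.
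\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:pair}]
Fix $\delta>0$ with $\lambda-\delta>\lambda'$ and $4\delta<\lambda$. We use the following result of Karlsson and Margulis \cite[Proposition 4.2]{KM}. For an integrable subadditive cocycle $a$ with growth rate $\lambda$ over an ergodic map, there are almost surely $k_0$ and infinitely many $n$ such that $a(0,n)-a(k,n)\ge(\lambda-\delta)k$ for all $k_0\le k\le n$. We apply it on the ergodic components of $\vartheta_1$. For $k<k_0$ we use $a(k,n)\le a(0,k)+a(0,n)$. Thus, for infinitely many $n$,
\begin{align}\label{eq:KM}
e^{a(k,n)-a(0,n)}\le\CC e^{-(\lambda-\delta)k},\qquad0\le k\le n,
\end{align}
with $\CC$ independent of $n$.

Lift the flow to $\R^2$, and fix such an $n$ and a number $c>0$. Choose a point $x_n$ and a vector $z$ with $|z|=ce^{-a(0,n)}$ and $|D\Phi_{n,0}(x_n)z|=c$. For $0\le k\le n$, set $x_k=\Phi_{n,k}(x_n)$ and $y_k=\Phi_{n,k}(x_n+z)$. By \eqref{eq:KM},
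\begin{align}\label{eq:close}
|y_k-x_k|\le\CC c\,e^{-(\lambda-\delta)k}.
\end{align}
We apply Taylor's formula to each map $\Phi_{k,k-1}$ at $x_k$. Using \eqref{eq:two}, \eqref{eq:D2}, and \eqref{eq:close}, we obtain
\begin{align*}
|y_0-x_0-D\Phi_{n,0}(x_n)z|\le\sum_{k=1}^ne^{a(0,k-1)}\|D^2\Phi_{k,k-1}\|_\infty|y_k-x_k|^2\le\CC c^2\sum_{k\ge1}e^{(4\delta-\lambda)k}.
\end{align*}
For a small $c$ independent of $n$, this gives $c/2\le|y_0-x_0|\le2c\le1$. Let $(x,y)$ be a limit point of the pairs $(x_0,y_0)$ in $\T^2\times\T^2$ as $n\to\infty$. Then $x\ne y$, and their trajectories satisfy \eqref{eq:close} for every $k$. Non-integer times are covered by \eqref{eq:two}.
\end{proof}

\begin{proposition}\label{prop:upper}
We have $s_*\le\max\{1,\gamma/\lambda\}$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
Suppose not, and take a non-integer $s$ with $\max\{1,\gamma/\lambda\}<s<s_*$. Then Section 4 applies. Choose $\lambda'\in(\gamma/s,\lambda)$ and
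\begin{align}\label{eq:delta}
0<\delta<\min\{\gamma,\ \beta\lambda'/2,\ \lambda'-\gamma/s\}.
\end{align}
For a deterministic source $F$ and an integer $M\ge1$, let $E_{F,M}\subset\Omega$ be the set of paths for which some $x,y\in\T^2$ satisfy
\begin{align*}
\sup_{t\ge0}e^{\lambda't}|\Phi_t(x)-\Phi_t(y)|\le M,\qquad\Big|\int_0^1e^{\gamma t}\big(F_t(\Phi_t(x))-F_t(\Phi_t(y))\big)\,dt\Big|\ge\frac1M .
\end{align*}
These conditions are closed in $(x,y)$, so $E_{F,M}$ is an event. If $x\neq y$, the integral is nonzero for some $F$ in the countable family $\mathbf 1_{[0,1/j]}(t)\,e_k$. By Lemma \ref{lem:pair}, we can therefore fix $F$ and $M$ such that $p:=\Prob(E_{F,M})>0$.

We solve \eqref{eq:control} with this source and $\tilde\omega_0=\omega_0$. By \eqref{eq:rho},
\begin{align*}
e^{\gamma t}\rho_t\circ\tilde\Phi_t=\int_0^te^{\gamma r}\big(\epsilon F_r-\epsilon Q_NF_r+\RR_r\big)\circ\tilde\Phi_r\,dr .
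\end{align*}
On the event $\{\tilde\omega\in E_{F,M}\}$, let $x,y$ be the corresponding points for the flow $\tilde\Phi$. We subtract the values of this identity at $x$ and $y$, and we use \eqref{eq:Fejer} and \eqref{eq:sup}. For all $t\ge1$, we get
\begin{align*}
e^{\gamma t}\big|\rho_t(\tilde\Phi_t(x))-\rho_t(\tilde\Phi_t(y))\big|\ge\frac\epsilon M-\CC\epsilon N^{-\beta/2}\int_0^\infty e^{\delta r}\big(Me^{-\lambda'r}\big)^{\beta/2}dr .
\end{align*}
The integral is finite by \eqref{eq:delta}, and $\CC$ does not depend on $N$ or $\epsilon$. Fix $N\ge N_0$ so that the last term is at most $\epsilon/(2M)$ with probability greater than $1-p/2$. By Lemma \ref{lem:Girsanov}, we can then fix $\epsilon>0$ so that $\Prob(\tilde\omega\in E_{F,M})>p/2$. Hence, with positive probability,
\begin{align}\label{eq:grow}
\|\nabla\rho_t\|_\infty\ge\frac{\epsilon}{2M^2}\,e^{(\lambda'-\gamma)t}\qquad\text{for all }t\ge1 .
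\end{align}

Since $s<s_*$, there is $R$ such that $\mu(\|\omega\|_{C^s}\le R)>1/2$. Almost surely, the times at which $\|\omega_t\|_{C^s}\le R$ have density greater than $1/2$. By absolute continuity, the same is true for $\tilde\omega$. So there are arbitrarily large times at which $\|\rho_t\|_{C^s}\le2R$. At those times, interpolation and \eqref{eq:sup} give
\begin{align*}
\|\nabla\rho_t\|_\infty\le C\|\rho_t\|_\infty^{1-1/s}\|\rho_t\|_{C^s}^{1/s}\le\CC e^{(\gamma/s+\delta-\gamma)t}.
\end{align*}
This contradicts \eqref{eq:grow}, because $\gamma/s+\delta<\lambda'$.
\end{proof}

Theorem \ref{thm:main} follows from Propositions \ref{prop:Lip}, \ref{prop:lower}, and \ref{prop:upper}, Corollary \ref{cor:pos}, and the bound $\lambda\le\E L_0$.

\begin{proof}[Proof of Corollary~\ref{cor:main}]
By Lemma \ref{lem:unique}, all ergodic measures but at most one have $s_*\le1$. The remaining one, if it exists, has $s_*<\infty$. Take a non-integer $\bar s$ larger than all these exponents. The ergodic decomposition gives (a).

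For (b), formula \eqref{eq:Lagr} below bounds $\E\|\omega_t\|_4^4$ uniformly in $t\geq 0$. Then \eqref{eq:eta} and \eqref{eq:B} give $\sup_{t\ge0}\E\|\omega_t\|_\infty<\infty$. Closed balls of $L^\infty$ are compact in $H^{-1}$, and on them the $H^{-1}$ topology is the weak-$*$ topology. So the time averages of the laws of $\omega_t$ are tight in $H^{-1}$, with uniformly small mass outside large $L^\infty$ balls. The semigroup maps bounded continuous functions on $H^{-1}$ to functions continuous on each such ball. Hence every limit point is invariant, by the Krylov-Bogoliubov argument as in \cite{BF20}. The set $\{\|\omega\|_{C^{\bar s}}\le R\}$ is closed in $H^{-1}$, so (b) follows from (a) and the portmanteau theorem.

For (c), let $\nu\le1$. The viscous term has a good sign in It\^o's formula for $\|\omega\|_4^4$, so $\int\|\omega\|_4^4\,d\mu_\nu\le C$. The maximum principle for $\eta$, whose source is now $G+\nu\Delta Z$, gives $\int\|\omega\|_\infty\,d\mu_\nu\le C$. Next, compare the viscous and inviscid solutions with the same noise path and the same datum in a fixed $L^\infty$ ball. On a finite interval their vorticities are bounded uniformly in $\nu$. By Yudovich's estimate (see \cite{Chemin}), the squared $L^2$ distance $z$ between their velocities satisfies $\dot z\le\CC(pz^{1-1/p}+\nu)$ for all $p\ge2$. Thus $z\to0$ as $\nu\to0$, uniformly on the ball. It follows that every limit point of $\mu_\nu$ is invariant for \eqref{eq:Euler}, and we conclude as in (b).
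\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma~\ref{lem:moments}]
We integrate \eqref{eq:eta} along characteristics and apply It\^o's formula to $Z_t(\Phi_t(x))$. For any solution and almost every $x$, this gives
\begin{align}\label{eq:Lagr}
\omega_t(\Phi_t(x))=e^{-\gamma t}\omega_0(x)+M_t(x),\qquad M_t(x)=\sum_kq_k\int_0^te^{-\gamma(t-r)}e_k(\Phi_r(x))\,dW^k_r .
\end{align}
The integrands are adapted, and the quadratic variation is at most $\gamma^{-1}\sum_kq_k^2$. Hence, for $n\ge4$,
\begin{align*}
\E\|M_t\|_4^n\le\int\E|M_t(x)|^n\,dx\le(Cn)^{n/2}.
\end{align*}
For the stationary solution, \eqref{eq:Lagr} shows that $\|M_t\|_4$ converges in law to $\|\omega_0\|_4$ as $t\to\infty$. By Fatou's lemma, $\E\exp(c\|\omega_0\|_4^2)\le C$ for some $c>0$.

By Jensen's inequality, $\E e^{pA_0}\le\E e^{2pB_0/\gamma}$. By \eqref{eq:B} and Young's inequality,
\begin{align*}
\frac{2p}\gamma B_0\le\frac c2\|\omega_0\|_4^2+C_p\|Z_0\|_{C^2}^2+C_{p,\kappa},
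\end{align*}
where $C_p$ does not depend on $\kappa$. Now $Z_0$ has the law of $(2\kappa)^{-1/2}(W_1-W_0)$. For large $\kappa$, the claim follows from the Cauchy-Schwarz inequality and Fernique's theorem. If $W$ is replaced by $\sigma W$ with $\sigma\le1$, the bound on $\omega_0$ remains valid and $Z$ is multiplied by $\sigma$. So the same argument applies to $B_0/\sigma$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:comp}]
We write $X\preceq X'$ if $X\le\CC e^{\delta(|r|+|t|)}X'$ for every $\delta>0$, with $\CC$ depending on $\delta$. For $\tau$ between $r$ and $t$, the bound \eqref{eq:two} gives $e^{a(\tau,t)}\preceq e^{\lambda|t-\tau|}$. This settles the case $s<1$.

Let $s\ge1$ and $\|f\|_{C^s}=1$. The function $\theta_\tau=f\circ\Phi_{\tau,r}$ is transported by $u$. For $1\le k\le s$, the tensor $\nabla^k\theta$ solves a linear equation along each trajectory:
\begin{align*}
\frac d{d\tau}\nabla^k\theta=\mathcal L_k(\nabla u)\,\nabla^k\theta+S_k .
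\end{align*}
Here $\mathcal L_k(\nabla u)$ is the sum of the actions of $-(Du)^{\mathsf T}$ on the $k$ indices, and $S_k$ is a linear combination of products $\nabla^ju\,\nabla^{k+1-j}\theta$ with $2\le j\le k$. The homogeneous propagator from $\tau$ to $t$ is the $k$-th tensor power of $(D\Phi_{t,\tau})^{\mathsf T}$, whose norm is at most $e^{ka(\tau,t)}$. Duhamel's formula and induction on $k$ give $\|\theta_t\|_{C^k}\preceq e^{k\lambda|t-r|}$.

Now let $s=k+\alpha$ with $\alpha\in(0,1)$, and consider the trajectories $X_\tau$ and $X'_\tau$ which pass through $x$ and $x'$ at time $t$. The difference $\nabla^k\theta_\tau(X_\tau)-\nabla^k\theta_\tau(X'_\tau)$ solves the linear equation along $X$, with a source bounded by
\begin{align*}
C\|u_\tau\|_{C^s}\|\theta_\tau\|_{C^k}|X_\tau-X'_\tau|^\alpha\preceq e^{k\lambda|\tau-r|+\alpha\lambda|t-\tau|}|x-x'|^\alpha .
\end{align*}
Its value at time $r$ is $\preceq e^{\alpha\lambda|t-r|}|x-x'|^\alpha$. By Duhamel's formula, its value at time $t$ is $\preceq e^{s\lambda|t-r|}|x-x'|^\alpha$.
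\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:temp}]
Let $n_t=1+\|\eta_t\|_{C^{1+\beta}}$. Estimating \eqref{eq:eta} and its gradient along characteristics gives, in integrated form,
\begin{align*}
\dot n\le C\big(Ln+\|u\|_{C^{1+\beta}}\|\nabla\eta\|_\infty+\|G\|_{C^{1+\beta}}\big).
\end{align*}
We have $\|u\|_{C^{1+\beta}}\le C(\|\eta\|_{C^\beta}+\|Z\|_{C^1})$ and $\|\eta\|_\infty\le2L+\|Z\|_\infty$. By interpolation, $\|\eta\|_{C^\beta}\|\eta\|_{C^1}\le C\|\eta\|_\infty\,n$. Therefore
\begin{align}\label{eq:logn}
\log n_t-\log n_r\le\int_r^t\Gamma_\tau\,d\tau\quad\text{for }r\le t,\qquad\Gamma=C\big(1+L+\|Z\|_{C^3}^2\big),
\end{align}
and $\E\Gamma_0<\infty$ by Proposition \ref{prop:Lip}. So the stationary increments $\log n_{k+1}-\log n_k$ have an integrable positive part. By Birkhoff's theorem, $|k|^{-1}\log n_k$ has almost sure limits in $[0,\infty]$ as $k\to\pm\infty$. By stationarity it tends to $0$ in probability, so both limits vanish. Non-integer times are covered by \eqref{eq:logn}, since $\int_k^{k+1}\Gamma_\tau\,d\tau=o(|k|)$. As $\|Z_t\|_{C^2}$ is tempered, the lemma follows.
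\end{proof}

\end{document}
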